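# Planted Clique Hardness Reaches the Recovery Threshold of Planted Submatrices and Dense Subgraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

An $n\times n$ Gaussian matrix hides a $k\times k$ submatrix of mean $\lambda$, with $k\gg\sqrt n$. Known efficient algorithms locate the submatrix only when $\delta=\lambda^2k^2/n$ is at least a constant, although detecting it is easy for much smaller $\delta$. Whether the hardness of recovery throughout this gap follows from planted clique has been open. Under the partite planted clique conjecture, we show that no efficient algorithm recovers a constant fraction of the submatrix when $\delta=o(1/\log n)$. The best earlier reduction, from the same conjecture, reached $\delta\ll\sqrt n/k$. The result carries over to graphs, where it proves the planted dense subgraph recovery conjecture for edge densities $n^{-o(1)}$. The same threshold holds for counting planted communities. The standard planted clique conjecture gives the same recovery threshold if a vanishing fraction of the planted vertices may carry a stronger signal. One reduction proves all of these results. It subtracts posterior means from the planted vector in a finite sweep whose corrections decay geometrically, simulates the subtracted terms, and encodes the clique in the centered remainder.

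## 1 Introduction

A planted structure can be much easier to detect than to find. Reductions between average-case problems usually transfer the hardness of detection, so they say little about such gaps. This paper gives a reduction that covers the whole gap for the planted submatrix and for its graph analogue at constant edge density.

We observe $Y=\lambda xx^\top+W$, where $W$ is symmetric Gaussian noise and $x$ is the indicator of a hidden set of about $k$ indices, with $\sqrt n\ll k\ll n$. Put
$$\delta:=\lambda^2k^2/n .$$
The sum of the entries detects the signal once $\delta\gg n/k^2$. The top eigenvector recovers most of the hidden set once $\delta\to\infty$, and message passing does so for $\delta>1/e$ [8, 9]. Chen and Xu [2] conjectured that efficient recovery is impossible well below this scale. Brennan, Bresler and Huleihel [5] adopted the graph version as a separate hardness assumption, the *planted dense subgraph recovery conjecture*, and asked whether it follows from planted clique. Bresler and Jiang [6] gave the first reduction that passes the detection threshold. It stops a polynomial factor short of the conjecture.

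We close that factor in the Gaussian model and in dense graphs. Table 1 compares the ranges. For graphs of density $n^{-\alpha}$ with fixed $\alpha>0$, our bound does not reach the conjectured threshold.

**Table 1. Hardness by Reduction for $k\gg\sqrt n$**

| assumption | task | hard when |
|---|---|---|
| planted clique [3, 4, 5] | detection, recovery | $\delta\ll n/k^2$ |
| partite planted clique [6] | recovery | $\delta\ll\sqrt n/k$ |
| partite planted clique (Corollary 1) | recovery | $\delta=o(1/\log n)$ |
| planted clique (Corollary 1) | recovery, signal at least $\lambda$ | $\delta=o(1/\log n)$ |
| partite planted clique (Theorem 3) | counting communities | $\delta=o(1/\log n)$ |

The first two rows ignore subpolynomial factors. For graphs of constant density, $\lambda$ is the gap between the edge probabilities, and the last three rows lose one more factor $\log n$.

### 1.1 Main Contributions

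1) *The recovery threshold.* Below the threshold, no efficient estimator finds more than a vanishing fraction of the hidden set. The bound also holds for estimators that output polynomially many candidates.

2) *A reduction for signals with nonzero mean.* The reduction maps planted clique instances to the planted model in total variation. It maps null instances to an explicit law that differs from pure noise, so easy detection is no obstacle.

3) *Hardness of counting.* That law does not depend on the number of planted communities. Models with different numbers of communities are therefore computationally indistinguishable below the same threshold.

### 1.2 Proof Techniques

A planted clique instance can be turned into a matrix $\gamma ss^\top+W$, where $s$ indicates the clique. Conjugating by a matrix $D$ replaces $s$ by $Ds$ and costs a factor $\|D\|^2$ in signal strength. If $Ds$ is to have independent centered coordinates, a random $D$ has small enough norm to reach $\delta\approx1$. The vector $x$ is not centered, and its mean gives $D$ a large singular value.

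For any vector $m$,
$$xx^\top=(x-m)(x-m)^\top+(mx^\top+xm^\top)-mm^\top. \tag{1}$$
Take $m=\mathbb Ex$. Inside Gaussian noise, the middle term can be simulated from a weak observation $y_1=\mu_1x+z_1$ with $\mu_1\asymp\sqrt\delta$. The reduction does not know $x$, but it can draw $y_1$ first and then plant an $x$ from the posterior law.

Under that posterior, $x-m$ is no longer centered. We therefore move $m$ to the posterior mean, which creates a new cross term and calls for a second observation. The second observation can be weaker than the first by a factor of about $\sqrt\delta$. After $r$ rounds the term left over has squared size $n^{O(1)}(Cr\delta)^r$, and the noise absorbs it.

### 1.3 Related Work

#### 1.3.1 Sweeps of Posterior Averages

The proof resembles an argument of Yu and Liu [1], whose term *sweep* we adopt. They compare two planted block models by correcting the likelihood score with posterior averages up to a finite order $r$. Each order gains a factor of the weak signal parameter, so a fixed order suffices when that parameter is polynomially small. The error bound of our reduction has a similar form. Their averages condition on the data and on the other labels, which a reduction cannot do. Ours condition only on observations that the reduction generates, and we prove the estimates for this version directly.

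The successive Gaussian observations are a form of stochastic localization [18]. Their recursion resembles Bolthausen's conditioning scheme [17] and the state evolution in [9].

#### 1.3.2 Reductions From Planted Clique

Ma and Wu [3] and Hajek, Wu and Xu [4] proved tight hardness of detection, which [5] extended. Cai, Liang and Rakhlin [15] gave a localization bound over a class of noise laws wider than independent Gaussian noise.

Several of our tools are known. The map from bits to Gaussians is from [3, 5], and the planting of diagonal entries is from [16]. Brennan and Bresler [7] developed reductions from partite planted clique that apply a design matrix and then complete the noise. Bresler and Jiang [6] used a centered random design and a mean-corrected null law. The new step is to center at a posterior mean and to simulate the resulting cross terms to all orders.

#### 1.3.3 Low-Degree Lower Bounds

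Schramm and Wein [10] established the recovery threshold for low-degree polynomials, and Sohn and Wein [11] obtained the sharp constant. Li [12] derives recovery lower bounds from low-degree hypotheses. Rush, Skerman, Wein and Yang [13] introduced the problem of counting communities and found its low-degree threshold, which Skeja et al. [14] made sharp. Our bounds lose logarithmic factors, but they apply to all efficient algorithms and assume only a clique conjecture.

### 1.4 Notation

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $\mathbf 1$ for the all-ones vector and $\mathrm{TV}$ for total variation distance. A GOE matrix is symmetric, with independent $\mathcal N(0,1)$ entries above the diagonal and $\mathcal N(0,2)$ entries on it. In the space $\mathrm{Sym}_n$ with the Frobenius inner product, its law is $\mathcal N(0,2I)$.

Constants $C,c$ may depend on the proportions $\pi$ defined below and on nothing else. *Efficient* means randomized worst-case polynomial time, with the model parameters given as input. As is usual for these reductions [5, 7], algorithms may use real arithmetic and sample Gaussians; see [3] on discretization.

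## 2 Problem Formulation

### 2.1 Observation Model

Throughout, $\sqrt n\log n\le k\le n/2$ and $\rho:=k/n$, so that $\sqrt\delta=\lambda\rho\sqrt n$. Fix a probability vector $\pi$ on $[R]$ with positive entries, and let $\nu$ be a law on the nonnegative integers. Draw weights $x_i\sim\nu$ and labels $\omega_i\sim\pi$, all independently, and observe
$$Y=\lambda\Theta+W,\qquad \Theta_{ij}:=x_ix_j\,\mathbf 1\{\omega_i=\omega_j\}/\pi_{\omega_i}, \tag{2}$$
where $W$ is an independent GOE matrix. For $\nu=\mathrm{Bern}(\rho)$ this is the community model of [13], with a GOE diagonal. If also $R=1$, it is the planted submatrix model.

In the *graph model*, each pair $i<j$ is an edge independently with probability $q+\Delta\Theta_{ij}$. For this model we put
$$\bar q:=\min\{q,1-q\},\qquad \lambda:=\frac{4\Delta\sqrt{\log n}}{\bar q},\qquad\text{so that}\qquad \delta=\frac{16k^2\Delta^2\log n}{n\bar q^2}. \tag{3}$$

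In the *fixed-size* models, $R=1$ and $x=\mathbf 1_S$ for a uniform $k$-subset $S$ of $[n]$. In the *rectangular* model, we observe $\lambda\mathbf 1_S\mathbf 1_{S'}^\top$ plus i.i.d. $\mathcal N(0,1)$ noise, for independent uniform $k$-subsets $S,S'$.

### 2.2 Hardness Assumptions

The null input is $G(N,1/2)$, with $N$ a multiple of $K$. The planted input has in addition a clique on $K$ random vertices. In the *standard* problem these form a uniform $K$-set. In the *partite* problem [7], the vertices are split into $K$ known parts of equal size, and the clique has one uniform vertex in each.

Each conjecture states that for every efficient test, the acceptance probabilities under the two inputs differ by $o(1)$. The *weak form* asserts this whenever $K\le N^{1/2-\varepsilon}$ for a fixed $\varepsilon>0$. The *strong form* asserts it whenever $K=o(\sqrt N)$.

**Definition 1 (Hard Regime).** Condition (H) holds for the standard or the partite problem if either

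- the weak form of its conjecture holds and $\delta\le n^{-\kappa}$ for a fixed $\kappa>0$, or
- the strong form holds and $\delta\log n\to0$.

### 2.3 The Sweep Reduction

Put $J:=1$ for a partite input. For a standard input put $J:=K$ and require $R=1$. For a sweep order $r\ge1$ let
$$\theta:=12\sqrt{r\delta},\qquad \mu_j:=3\sqrt\delta\,\theta^{j-1}\quad(1\le j\le r),\qquad \tau:=\sum_{j=1}^r\mu_j^2,\qquad L:=\lceil\log n\rceil .$$
We divide the noise variance into the shares
$$\sigma_1^2:=\frac14,\qquad \sigma_j^2:=\frac1{4r}\quad(2\le j\le r),\qquad \sigma_0^2:=1-\sum_{j=1}^r\sigma_j^2\ge\frac12 .$$
The weight law is
$$\nu_J(t)\ \propto\ \binom Jt\Big(\frac{\rho}{J-\rho}\Big)^te^{\tau t(t-1)/2},\qquad 0\le t\le\min\{J,L\}. \tag{4}$$
In particular $\nu_1=\mathrm{Bern}(\rho)$.

Given $y=(y_1,\dots,y_r)$ with $y_j\in\mathbb R^n$, define
$$\bar y_j:=y_j-\frac{\mu_j}2\mathbf 1,\qquad h_j:=\sum_{l\le j}\mu_l\bar y_l,\qquad m_j:=\psi(h_j),\qquad \psi(h):=\frac{J\rho e^h}{J-\rho+\rho e^h}, \tag{5}$$
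where $\psi$ acts on each coordinate. Let $d_0:=m_0=\rho\mathbf 1$, $d_j:=m_j-m_{j-1}$ and $m:=m_r$. Define the linear maps $\mathcal A_j:\mathbb R^n\to\mathrm{Sym}_n$ by
$$\mathcal A_jz:=\frac\lambda{\mu_j}\big(d_{j-1}z^\top+zd_{j-1}^\top\big)\quad\text{if }\ \frac{2\lambda\|d_{j-1}\|}{\mu_j}\le\sqrt2\,\sigma_j, \tag{6}$$
and $\mathcal A_j:=0$ otherwise. Thus $\|\mathcal A_j\|\le\sqrt2\sigma_j$ always, and $\mathcal A_j$ depends only on $y_1,\dots,y_{j-1}$.

**Algorithm 1 (Sweep Reduction).** The input is a graph on $K\lceil n/K\rceil$ vertices.

1. Draw $x'\sim\nu_J^{\otimes n}$ and, given $x'$, independent $y_j\sim\mathcal N(\mu_jx',I_n)$ for $j\le r$. Discard $x'$.
2. Compute $m$ and the maps $\mathcal A_j$.
3. If $\|m\|_\infty\le2\rho$, apply Lemma 3 to the graph and $m$ to obtain matrices $U_0,\dots,U_{R-1},U'$ of signal strength $\lambda_*$. Otherwise let these be independent GOE matrices.
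4. Set $U:=(\lambda/\lambda_*)\sum_cU_c+(\sigma_0^2-R\lambda^2/\lambda_*^2)^{1/2}\widetilde W$, with a fresh GOE matrix $\widetilde W$.
5. For $j\le r$, draw $N_j\sim\mathcal N(0,2\sigma_j^2I-\mathcal A_j\mathcal A_j^*)$ in $\mathrm{Sym}_n$ with fresh randomness.
6. Return $Y:=U+\sum_{j=1}^r(\mathcal A_jy_j+N_j)-\lambda mm^\top$ and the held-out matrix $U'$.

## 3 Main Results

### 3.1 The Reduction

**Theorem 1 (Sweep Reduction).** There are $c_0,c_1,C,n_0>0$, depending only on $\pi$, with the following property. Let $n\ge n_0$, $1\le K\le\sqrt n$, $1\le r\le\lceil2\log n\rceil$ and
$$\delta\log n\le c_0K^2/n. \tag{7}$$
Put $\lambda_*:=c_1K/(k\sqrt{\log n})$ and $e_n:=CK/\sqrt n+n\theta^{r+1}$. Then $\theta\le1/e$, Algorithm 1 is efficient, and the following hold.

(i) On a planted input, the output is within $e_n$ in total variation of a pair $(Y^\circ,U^\circ)$. This pair is defined jointly with $(x,\omega,m)$ so that $(x,\omega,Y^\circ)$ follows (2) with $\nu=\nu_J$, and
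$$U^\circ=\lambda_*(x-m)(x-m)^\top+W',\qquad \mathbb P\Big(\|m-\rho\mathbf 1\|_\infty>38\rho\sqrt{\delta\log n}\Big)\le e_n .$$
Here $W'$ is a GOE matrix independent of $(x,\omega,m,Y^\circ)$.

(ii) On a null input, the output is within $e_n$ of $Q\otimes\mathrm{GOE}$, where the law $Q$ does not depend on $R$ or $\pi$.

If $\delta\le n^{-\kappa}$, any fixed order $r\ge2/\kappa$ gives $n\theta^{r+1}\to0$. The order $r=\lceil2\log n\rceil$ always does.

**Remark 1 (Why All Orders Are Needed).** The following heuristic is not used in the proofs. Against pure noise, the signed count of a tree with $j$ edges has squared signal-to-noise ratio about $(k^2/n)\delta^j$. The cases $j=1$ and $j=2$ give the first two rows of Table 1. As $\delta$ approaches one, the image of the null input must reproduce ever larger trees. The law $Q$ does so without matching them one at a time.

### 3.2 Hardness of Recovery

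**Theorem 2 (Correlation Bound).** Fix $\varepsilon>0$ and let $R=1$.

(i) Assume (H) for the partite problem, and let $\nu=\mathrm{Bern}(\rho)$. Let an efficient algorithm map $Y$ to a list of unit vectors. With probability $1-o(1)$, every $f$ in the list satisfies
$$|\langle f,x-\rho\mathbf 1\rangle|\le38\rho\sqrt{\delta\log n}\,\|f\|_1+n^\varepsilon\big(k/\sqrt n\big)^{1/2}. \tag{8}$$

(ii) Assume (H) for the standard problem. Then the same holds for a law $\nu$ on $\{0,\dots,L\}$ that does not depend on the algorithm and has $\nu(1)=\rho+O(\rho^2)$ and $\nu([2,\infty))=O(\rho^2)$.

If $k\ge n^{1/2+a}$ for a fixed $a>0$, then (8) with $\varepsilon<a/2$ gives $\langle f,x\rangle\le(1+o(1))k/\sqrt n$. The constant vector attains this value without looking at the data.

**Corollary 1 (Recovery Threshold).** Fix $\varepsilon>0$ and let $k=o(n)$ be an integer.

(i) Assume (H) for the partite problem. In the fixed-size Gaussian and graph models and in the rectangular model, every efficient estimator $\widehat S$ of size $k$ satisfies, with probability $1-o(1)$,
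$$\frac{|\widehat S\cap S|}k\le(1+o(1))\frac kn+n^{-1/4+\varepsilon}.$$

(ii) Assume (H) for the standard problem. The same holds when the planted vertices carry i.i.d. positive integer weights from a suitable law, under which a weight equals $1$ with probability $1-O(k/n)$.

By (3), part (i) applies under the weak conjecture whenever $\bar q\ge n^{-o(1)}$ and $k^2\Delta^2/(q(1-q))\le n^{1-\kappa}$. This is the planted dense subgraph recovery conjecture at these densities, for weak as well as exact recovery. Part (ii) gives the same threshold for the formulation in which the planted means are only required to be at least $\lambda$, as in [3].

### 3.3 Hardness of Counting

**Theorem 3 (Counting Communities).** Assume (H) for the partite problem, let $\nu=\mathrm{Bern}(\rho)$, and fix proportions $\pi$ and $\pi'$ of any lengths. In the Gaussian model and in the graph model, the acceptance probabilities of an efficient test under $\pi$ and under $\pi'$ differ by $o(1)$.

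## 4 Proof of the Reduction

In this section the hypotheses of Theorem 1 hold, $c_0$ is small and $n$ is large. By (7), $\delta\log n\le c_0$. Hence
$$\theta\le1/e,\qquad \tau L\le1,\qquad \mu_1L\le\sqrt{\log n},\qquad 19\sqrt{\delta\log n}\le\log2. \tag{9}$$

We compare Algorithm 1 with an *ideal experiment*, in which $y$ observes the planted vector itself. There $x\sim\nu_J^{\otimes n}$, $\omega\sim\pi^{\otimes n}$ and $z_1,\dots,z_r\sim\mathcal N(0,I_n)$ are independent, and $y_j:=\mu_jx+z_j$.

Let $\chi_0=1,\chi_1,\dots,\chi_{R-1}$ be an orthonormal basis of $L^2(\pi)$. Then $\sum_c\chi_c(a)\chi_c(b)=\mathbf 1\{a=b\}/\pi_a$. Put
$$v_0:=x-m,\qquad v_c:=\big(x_i\chi_c(\omega_i)\big)_{i\le n}\quad(1\le c<R). \tag{10}$$
By (1),
$$\Theta=\sum_{c=0}^{R-1}v_cv_c^\top+mx^\top+xm^\top-mm^\top. \tag{11}$$

### 4.1 The Posterior Means

Let $\mathcal G$ be the event that $\|\bar y_j\|_\infty\le4\sqrt{\log n}$ and $\|\bar y_j\|\le2\sqrt n$ for all $j\le r$. It depends only on $y$.

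**Lemma 1 (Posterior and Increments).** In the ideal experiment the following hold.

(i) $\nu_J(1)=\rho+O(\rho^2)$, $\nu_J([2,\infty))=O(\rho^2)$ and $\mathbb P(\mathcal G^c)\le C(\delta+1/n)$.

(ii) Given $y$, the $x_i$ are independent, and $x_i$ has the law $\mathrm{Bin}(J,m(i)/J)$ conditioned to be at most $L$. Here $m(i)$ is the $i$-th coordinate of $m$.

(iii) On $\mathcal G$ we have $\|m\|_\infty\le2\rho$, $\|m-\rho\mathbf 1\|_\infty\le38\rho\sqrt{\delta\log n}$ and $\|d_j\|\le4\rho\sqrt n\,\mu_j$ for $1\le j\le r$. Moreover, the condition in (6) holds for every $j\le r$.

*Proof.* (i) By (4) and (9), for $t<\min\{J,L\}$,
$$\frac{\nu_J(t+1)}{\nu_J(t)}=\frac{J-t}{t+1}\cdot\frac{\rho\,e^{\tau t}}{J-\rho}\le\frac{2e\rho}{t+1}.$$
At $t=0$ the ratio is $\rho+O(\rho^2)$. This gives the first two claims and $\mathbb Ex_i^2\le C$.

Next, $\bar y_j=z_j+\mu_j(x-\frac12\mathbf 1)$. The second term has sup norm at most $\mu_1L\le\sqrt{\log n}$. By Markov's inequality, $\mu_1\|x-\frac12\mathbf 1\|\le\sqrt n/2$ except with probability $C\delta$. Gaussian tail bounds give $\|z_j\|_\infty\le3\sqrt{\log n}$ and $\|z_j\|\le\frac32\sqrt n$ for all $j$, except with probability $r(2n^{-7/2}+e^{-n/8})$.

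(ii) The pairs $(x_i,(y_j(i))_{j\le r})$ are independent across $i$. The likelihood of $x_i=t$ is proportional to
$$\prod_je^{\mu_jy_j(i)t-\mu_j^2t^2/2}=e^{th_r(i)-\tau t(t-1)/2}.$$
Multiplying by (4) leaves $\binom Jt\big(\rho e^{h_r(i)}/(J-\rho)\big)^t$ on $t\le\min\{J,L\}$. These are binomial weights with success probability $\psi(h_r(i))/J$.

(iii) On $\mathcal G$,
$$\|h_j\|_\infty\le\frac{3\sqrt\delta}{1-\theta}\cdot4\sqrt{\log n}\le19\sqrt{\delta\log n}\le\log2 .$$
Since $\psi(0)=\rho$ and $0\le\psi'\le\psi$, both $\psi$ and $\psi'$ are at most $2\rho$ on $[-\log2,\log2]$. This gives the bounds on $m$, and $\|d_j\|\le2\rho\mu_j\|\bar y_j\|\le4\rho\sqrt n\,\mu_j$. Finally,
$$\frac{2\lambda\|d_0\|}{\mu_1}=\frac23\le\sqrt2\sigma_1,\qquad \frac{2\lambda\|d_{j-1}\|}{\mu_j}\le\frac{8\sqrt\delta}\theta=\frac2{3\sqrt r}\le\sqrt2\sigma_j\quad(j\ge2).\qquad\square$$

### 4.2 The Sweep

The vector $m$ depends on the noises $z_j$, and these noises also enter $Y$. The next lemma shows that the total noise is still a GOE matrix independent of the signal. The reason is that each $z_j$ is multiplied by an increment that is fixed before $z_j$ is drawn.

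**Lemma 2 (Sweep).** In the ideal experiment, let $U:=\lambda\sum_cv_cv_c^\top+\sigma_0W_0$ with an independent GOE matrix $W_0$. Form $Y$ by steps 5 and 6 of Algorithm 1. There is a matrix $Y^\circ$ such that $(x,\omega,Y^\circ)$ follows (2) and
$$\mathrm{TV}\big((x,\omega,y,Y),(x,\omega,y,Y^\circ)\big)\le\mathbb P(\mathcal G^c)+n\theta^{r+1}.$$

*Proof.* *Noise.* Let $\mathcal F_j$ be generated by $x$, $\omega$ and $(z_l,N_l)_{l\le j}$, and put $W_j:=(\mathcal A_jz_j+N_j)/\sigma_j$ for $1\le j\le r$. The map $\mathcal A_j$ is $\mathcal F_{j-1}$-measurable. Given $\mathcal F_{j-1}$, the terms $\mathcal A_jz_j$ and $N_j$ are independent centered Gaussians whose covariances sum to $2\sigma_j^2I$. So $W_j$ is a GOE matrix independent of $\mathcal F_{j-1}$, and it is $\mathcal F_j$-measurable.

Also $W_0$ is independent of $\mathcal F_r$. Hence $W_0,\dots,W_r$ are independent GOE matrices, independent of $(x,\omega)$. As $\sum_{j=0}^r\sigma_j^2=1$, the matrix
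$$Y^\circ:=\lambda\Theta+\sum_{j=0}^r\sigma_jW_j$$
follows (2).

*Signal.* On $\mathcal G$, Lemma 1(iii) gives
$$\mathcal A_jy_j+N_j=\lambda\big(d_{j-1}x^\top+xd_{j-1}^\top\big)+\sigma_jW_j .$$
The increments telescope: $\sum_{j=1}^rd_{j-1}=m-d_r$. By (11), on $\mathcal G$,
$$Y=Y^\circ-E,\qquad E:=\lambda\big(d_rx^\top+xd_r^\top\big).$$

*Remainder.* On $\mathcal G$, the bounds $\|x\|\le L\sqrt n$ and $\theta^2\ge144\delta$ give
$$\|E\|_F\le8\sqrt\delta\,\mu_rL\sqrt n=24\,\delta\,\theta^{r-1}L\sqrt n\le n\theta^{r+1}.$$
Given $\mathcal F_r$, both $Y$ and $Y^\circ$ are Gaussian with covariance $2\sigma_0^2I\succeq I$, and on $\mathcal G$ their means differ by $E$. Their conditional total variation distance is then at most $\|E\|_F$. Averaging over $\mathcal F_r$ proves the claim. $\square$

### 4.3 Encoding the Centered Part

**Lemma 3 (Centered Encoding).** There is an efficient map that takes the input graph and a vector $m\in[0,2\rho]^n$ and returns $(U_0,\dots,U_{R-1},U')$ with the following laws, up to total variation $CK/\sqrt n$.

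(i) On a null input, the matrices are independent GOE matrices.

(ii) On a planted input, they equal $\lambda_*v_0v_0^\top,\dots,\lambda_*v_{R-1}v_{R-1}^\top$ and $\lambda_*v_0v_0^\top$, plus independent GOE matrices. The $v_c$ are given by (10), with independent $x_i\sim\mathrm{Bin}(J,m(i)/J)$ and $\omega_i\sim\pi$.

*Proof.* *Copies.* By Lemma 4 of the Appendix, we may assume that we hold a matrix $M$ of size $N=4K\lceil n/K\rceil\le8n$. It is a GOE matrix on a null input. On a planted input it is a GOE matrix plus $\gamma ss^\top$, where $\gamma=1/(4\sqrt{\log n})$ and $s$ indicates the clique.

Append $R$ fresh GOE matrices to $M$, and mix the $R+1$ matrices by an orthogonal matrix whose first column is $(R+1)^{-1/2}\mathbf 1$. This gives $M_0,\dots,M_R$ with independent GOE noises and, in the planted case, the common signal $\gamma ss^\top/\sqrt{R+1}$.

*Design.* For a standard input, call every pair $(i,a)\in[n]\times[N]$ *active*. For a partite input, split $[n]$ into $K$ groups of size at most $\lceil n/K\rceil$. Call $(i,a)$ active if the group of $i$ and the part of $a$ have the same index. In both cases each $i$ is active with exactly $J$ clique vertices, and each row and column has at most $JN/K$ active pairs.

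For each active pair, draw $\beta_{ia}\sim\mathrm{Bern}(m(i)/J)$ and $\omega_{ia}\sim\pi$ independently. Set
$$(D_0)_{ia}:=\beta_{ia}-m(i)/J,\qquad (D_c)_{ia}:=\beta_{ia}\chi_c(\omega_{ia})\quad(1\le c<R).$$
Set the other entries to zero, and let $D_R:=D_0$.

In the planted case, let $x_i$ be the sum of $\beta_{ia}$ over the clique vertices $a$ active with $i$. If $R>1$, there is one such $a$, and we let $\omega_i:=\omega_{ia}$. For every value of $s$, the pair $(x,\omega)$ has the law stated in (ii), and $D_cs=v_c$ for $c<R$.

*Norm.* We use the bound of Bandeira and van Handel [19, Corollary 3.12 and Remark 3.13]. Let a symmetric $d\times d$ matrix $X$ have independent centered entries on and above the diagonal, bounded by $b$, and let the variances in each row sum to at most $V$. Then, with an absolute constant $C$,
$$\mathbb P\big(\|X\|>C\sqrt V+t\big)\le d\,e^{-t^2/(Cb^2)}.$$

The entries of $D_c$ are independent, centered and bounded by $(\min_a\pi_a)^{-1/2}$. Each active entry has variance at most $2\rho/J$. The variances in any row or column therefore sum to at most $2\rho N/K\le16k/K$. Apply the bound to the symmetric dilation of $D_c$. Since $k/K\ge\log n$, there is a constant $C_1$ such that
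$$\max_c\|D_c\|^2\le B:=C_1k/K$$
except with probability $1/n$. If this fails, return independent GOE matrices.

*Output.* Otherwise the map $\mathcal D_c:X\mapsto D_cXD_c^\top/B$ is a contraction from $\mathrm{Sym}_N$ to $\mathrm{Sym}_n$. Let $U_c$ be $\mathcal D_cM_c$ plus a fresh Gaussian with covariance $2(I-\mathcal D_c\mathcal D_c^*)$, and put $U':=U_R$.

Given $s$ and all the design variables, the noises of the $U_c$ are independent GOE matrices. In the planted case the signal of $U_c$ is $\lambda_*(D_cs)(D_cs)^\top$, where
$$\lambda_*=\frac\gamma{B\sqrt{R+1}}=\frac{c_1K}{k\sqrt{\log n}},\qquad c_1:=\frac1{4C_1\sqrt{R+1}}.\qquad\square$$

### 4.4 Proof of Theorem 1

By (7), $\lambda^2/\lambda_*^2=\delta n\log n/(c_1K)^2\le c_0/c_1^2$. For small $c_0$ this is at most $1/(2R)$, so step 4 is well defined. Every step is efficient.

(i) The vector $y$ has the same law in Algorithm 1 and in the ideal experiment. Fix $y\in\mathcal G$, so that $\|m\|_\infty\le2\rho\le1$. By Lemma 1(ii), the law of $(x,\omega)$ in Lemma 3(ii) differs from its ideal conditional law only by the conditioning on $\max_ix_i\le L$. A binomial variable of mean at most one exceeds $L$ with probability at most $1/(L+1)!$. The two laws are thus within $n/(L+1)!\le1/n$.

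Extend the ideal experiment by the matrices described in Lemma 3(ii), with fresh noises, and call the last of them $U^\circ$. By Lemma 1(i) and (7), $\mathbb P(\mathcal G^c)\le CK/\sqrt n$. Hence $(y,U_0,\dots,U_{R-1},U')$ is within $CK/\sqrt n$ of its ideal counterpart. Steps 4–6 are a randomized function of this tuple and cannot increase the distance.

In the ideal experiment, step 4 gives $U=\lambda\sum_cv_cv_c^\top+\sigma_0W_0$, and the noise of $U^\circ$ is independent of everything else. Lemma 2 now replaces $Y$ by $Y^\circ$. The bound on $m$ is Lemma 1(iii).

(ii) Up to total variation $CK/\sqrt n$, step 3 returns independent GOE matrices that are independent of $y$. Then $U=\sigma_0W_0$, and $U'$ is independent of
$$Y=\sigma_0W_0+\sum_{j=1}^r(\mathcal A_jy_j+N_j)-\lambda mm^\top .$$
The law $Q$ of this matrix involves neither $R$ nor $\pi$. $\square$

## 5 Proof of the Lower Bounds

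### 5.1 Parameters and Passage to Graphs

We may assume $\varepsilon\le1/4$. Take $r=\lceil2\log n\rceil$. Under the weak and the strong form of (H), respectively, take
$$K=\big\lfloor n^{1/2-\min\{\varepsilon,\kappa/4\}}\big\rfloor\qquad\text{and}\qquad K=\Big\lceil\sqrt n\,\max\big\{(\delta\log n)^{1/4},1/\log n\big\}\Big\rceil .$$
In both cases the assumed conjecture applies to the input of Algorithm 1. For large $n$, (7) holds and $K\ge\frac12n^{1/2-\varepsilon}$. Also $e_n\to0$.

To pass from $Y$ to the graph model, let $\lambda$ be as in (3). Include each edge $ij$ independently with probability $q+\Delta Y_{ij}/\lambda$, clipped to $[0,1]$. No clipping occurs when $|Y_{ij}|\le4\sqrt{\log n}$.

Since $k\ge\sqrt n\log n$, we have $\lambda\le\sqrt\delta/\log n$. Hence $\lambda\Theta_{ij}\le C\lambda L^2\le\sqrt{\log n}$ for large $n$, and clipping requires $|W_{ij}|>3\sqrt{\log n}$. Given $\Theta$, the edges are therefore independent with probabilities $q+\Delta\Theta_{ij}+O(n^{-4})$. The graph is within $O(n^{-2})$ of the graph model, jointly with $(x,\omega)$. This map does not depend on $\pi$, so it suffices to treat Gaussian observations.

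### 5.2 Proof of Theorem 2

Take $\nu=\nu_J$, which has the stated properties by Lemma 1(i). Suppose that, for infinitely many $n$, some vector in the list violates (8) with probability at least $\alpha>0$. We test for a clique as follows. Run Algorithm 1, compute the list from $Y$, and accept if $f^\top U'f>\log n$ for some $f$ in the list.

For a unit vector $f$ and an independent GOE matrix $W'$, we have $f^\top W'f\sim\mathcal N(0,2)$. The list has polynomial length. So with probability $1-o(1)$, $|f^\top W'f|<\log n$ for all of its members. By Theorem 1(ii), the test accepts a null input with probability $o(1)$.

On a planted input, replace the output by $(Y^\circ,U^\circ)$, at a cost $e_n$. With probability at least $\alpha-o(1)$, some listed $f$ violates (8) and $\|m-\rho\mathbf 1\|_\infty\le38\rho\sqrt{\delta\log n}$. For this $f$,
$$|\langle f,x-m\rangle|>n^\varepsilon\big(k/\sqrt n\big)^{1/2},$$
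and for large $n$,
$$\lambda_*\langle f,x-m\rangle^2\ge\frac{c_1Kn^{2\varepsilon}}{\sqrt{n\log n}}\ge\frac{c_1n^\varepsilon}{2\sqrt{\log n}}\ge2\log n .$$
The noise $W'$ is independent of the list. The test thus accepts with probability at least $\alpha-o(1)$ for infinitely many $n$, which contradicts the conjecture. $\square$

### 5.3 Proof of Corollary 1

Let $\eta:=(k/n)^{1/2}+k^{-1/3}$. Apply Theorem 2 with exponent $\varepsilon/2$ and density $\rho':=(1+\eta)k/n$. This changes $\delta$ by a factor $1+o(1)$. The support of $x$ has binomial size with mean $(1+\eta)k(1+O(k/n))\ge(1+\eta/2)k$. As $\eta\sqrt k\to\infty$, it has at least $k$ elements with probability $1-o(1)$.

For each $t\le n$, form $Y^{(t)}$ by replacing every entry that has an index above $t$ with fresh noise, and then relabeling the vertices uniformly at random. Let $t^*$ be the position of the $k$-th nonzero coordinate of $x$. Given that $t^*$ exists, $Y^{(t^*)}$ has a uniform planted $k$-set with i.i.d. weights from $\nu$ conditioned to be positive. In part (i) all these weights are $1$, so this is exactly the fixed-size model. In part (ii) each is $1$ with probability $1-O(k/n)$.

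Run the estimator on every $Y^{(t)}$, undo the relabeling, and list the vectors $\mathbf 1_{\widehat S}/\sqrt k$. For $t=t^*$, (8) gives, with probability $1-o(1)$,
$$|\widehat S\cap S|\le\langle\mathbf 1_{\widehat S},x\rangle\le(1+o(1))\rho'k+\sqrt k\,n^{\varepsilon/2}\big(2k/\sqrt n\big)^{1/2}.$$
This implies the claimed bound.

For the rectangular model, start with $2n$ vertices and density $\rho'$, which multiplies $\delta$ by $2+o(1)$. Take the block between the two halves, and truncate and relabel its rows and columns separately. The same argument applies to the resulting $n^2$ candidates. $\square$

### 5.4 Proof of Theorem 3

Compose the test with Algorithm 1, run with the proportions $\pi$. By Theorem 1 and the partite conjecture, the acceptance probabilities of the test under (2) and under $Q$ differ by $o(1)$. The same holds for $\pi'$, with the same $K$, $r$ and $Q$. The triangle inequality gives the claim. $\square$

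## 6 Conclusion

For Gaussian matrices and dense graphs, the partite planted clique conjecture accounts for the whole gap between detecting a planted community and recovering it, up to logarithmic factors. It also places the threshold for counting communities at the recovery threshold. The reduction generates the easily detected part of the signal from a few weak observations, and it needs the clique only for the centered part.

Three questions remain. At density $q=n^{-\alpha}$, our condition falls short of the conjectured one by a factor $q$. From the standard conjecture we obtain planted weights that are almost all equal to one, and we do not know how to remove the exceptions. The reduction also does not identify the constant $1/e$ predicted by message passing and by low-degree polynomials.

## Appendix: Proof of the Gaussian Conversion

The following lemma combines constructions from [3, 5, 7, 16]. We include a proof that covers both clique problems.

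**Lemma 4 (Gaussian Conversion).** Let $n$ be large, $K\le\sqrt n$, $N=4K\lceil n/K\rceil$ and $\gamma=1/(4\sqrt{\log n})$. There is an efficient map from graphs on $N/4$ vertices to $\mathrm{Sym}_N$ with the following output laws, up to total variation $CK/\sqrt n$. A null input gives a GOE matrix $W$. A planted input gives $\gamma ss^\top+W$, where $s$ is independent of $W$ and indicates a random $K$-subset of $[N]$ of the same type, standard or partite.

*Proof.* *Diagonal.* Regard a standard input as having a single part. Enlarge each part by a factor of four, and draw i.i.d. fair bits $b_a$ for $a\in[N]$. By Hoeffding's inequality, at least a quarter of the bits in every part equal one, except with probability $Ke^{-\sqrt n/2}$.

On that event, place the input vertices of each part at uniformly random distinct positions of that part with $b_a=1$. Copy the adjacency matrix to these positions, fill the other off-diagonal entries symmetrically with fair bits, and put $b$ on the diagonal. Up to the exceptional event, a null input gives i.i.d. fair bits on and above the diagonal.

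For a planted input, consider the target law in which $s$ is drawn first, all entries with $s_as_{a'}=1$ equal one (including those on the diagonal), and the rest are fair bits. Under both laws, given $b$, the clique is uniform among the admissible sets contained in $\{a:b_a=1\}$. The other entries then have the same conditional law. So it suffices to compare the two laws of $b$.

The target law of $b$ has density $\mathbb E_s\big[2^K\prod_{a:s_a=1}b_a\big]$ with respect to fair bits. With $s'$ an independent copy of $s$, the second moment of this density is
$$\mathbb E\,2^{\langle s,s'\rangle}\le(1+K/N)^K\le e^{K^2/N}.$$
The first step is an equality in the partite case. In the standard case it is Hoeffding's theorem [20] that a convex function of a sample sum has no larger mean without replacement than with replacement. Since $K^2/N\le1/4$, the total variation distance is at most $\frac12(e^{K^2/N}-1)^{1/2}\le K/\sqrt N$.

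*Bits to Gaussians.* Let $g$ and $g_\gamma$ be the densities of $\mathcal N(0,1)$ and $\mathcal N(\gamma,1)$. Independently for each entry on or above the diagonal, replace a one by a sample from $g_\gamma$. Replace a zero by a sample from the density proportional to $(2g-g_\gamma)_+$. Rejection sampling from $g$ produces the latter with success probability at least $1/2$ per trial, so we may stop after $n$ trials at exponentially small cost.

We have
$$\zeta:=\int(g_\gamma-2g)_+\le\mathbb P\Big(\mathcal N(0,1)>\frac{\log2}\gamma-\frac\gamma2\Big)\le n^{-3}.$$
A fair bit is mapped to the density $\frac12g_\gamma+\frac12(2g-g_\gamma)_+/(1+\zeta)$, which is within $\zeta$ of $g$ in $L^1$. The total error over all entries is at most $N^2\zeta\le64/n$. Finally, add an independent $\mathcal N(0,1)$ variable to each diagonal entry. $\square$
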